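# The quadratic conductor formula and the local $\mathbb A^1$-degree of a gradient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Grothendieck–Witt refinement of the conductor formula of Milnor, Deligne and Bloch. In characteristic zero it holds for arbitrary singularities, isolated or not. In odd characteristic it holds whenever the special fibre has a log resolution, and wild ramification is allowed. The formula contains an explicit quadratic Swan conductor, which can be nonzero even in characteristic zero. As a consequence, we express the $\mathbb A^1$-Milnor number of every isolated hypersurface singularity in characteristic zero through its motivic Milnor fibre and a resolution. For plane curves we obtain a closed formula in terms of intersection numbers of branches.

## 1. Introduction

Let $k$ be a perfect field of characteristic $\ne2$. In $\mathrm{GW}(k)$, let $\langle a\rangle$ be the form $az^2$, and put $\mathbb H=1+\langle-1\rangle$ and $\epsilon=-\langle-1\rangle$. We write $\chi:K_0(\mathrm{Var}_k)\to\mathrm{GW}(k)$ for the compactly supported quadratic Euler characteristic [LPS, Az1, BM]. It is a ring homomorphism with $\chi(\mathbb A^1)=\langle-1\rangle$.

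### What was known

The local $\mathbb A^1$-degree is well understood algebraically. It equals the Scheja–Storch form at rational points [KW], at separable points [B+], and at all closed points [BW, BMP].

Its geometric meaning for singularities is much less understood. Let $f$ be a function of $n$ variables with an isolated critical point $x$. Kass and Wickelgren [KW] define the $\mathbb A^1$-Milnor number $\mu_x(f)=\deg^{\mathbb A^1}_x(\operatorname{grad}f)$. Over $\mathbb C$, Milnor [Mi] proved that $(-1)^{n-1}\mu_x(f)$ is the reduced Euler characteristic of the Milnor fibre. Deligne [De] extended this to characteristic $p$, where a Swan conductor appears. Bloch's conductor formula (see [KS]) allows non-isolated singularities.

Levine, Pepin Lehalleur and Srinivas [LPS] asked for a quadratic refinement of these formulas, and showed that the obvious one is false. For a degeneration of hypersurfaces to the cone over a smooth hypersurface of degree $e$ prime to the characteristic, they found
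$$\operatorname{sp}_t\chi(X_K)-\chi(X_0)=\langle e\rangle-1+(-\langle e\rangle)^{n-1}\mu_x(f).\tag{1}$$
Here $X_K$ and $X_0$ are the generic and special fibres, and $\operatorname{sp}_t$ is the specialization map with $\langle t\rangle\mapsto1$. They also treated certain weighted cones. They remark that they have no conceptual interpretation of the correction terms and do not know what the quadratic Swan conductor should be.

The best previous result is due to Azouri [Az1]. It extends their formulas, in characteristic zero, to isolated semi-quasi-homogeneous singularities whose weights are pairwise coprime and divide the degree. The survey [Az2] asks for which maps an uncorrected formula holds, possibly with non-isolated singularities. Related global formulas are Levine's Riemann–Hurwitz formula [Le1] and the Grothendieck–Ogg–Shafarevich formula of Jin and Yang [JY].

### What is new

A divisor with smooth, not necessarily connected, components $E_i$ meeting transversally is called an *snc divisor*. We put $E_I=\bigcap_{i\in I}E_i$ and $E_I^\circ=E_I\smallsetminus\bigcup_{j\notin I}E_j$. For $I=\emptyset$, $E_I$ is the ambient variety.

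Let $X$ be smooth and projective of pure dimension $n$ over $k$. Let $f:X\to C$ be a flat morphism to a smooth projective connected curve, with smooth generic fibre. Fix $c\in C(k)$ and a uniformizer $t$ at $c$. Put $K=k((t))$ and $X_0=f^{-1}(c)$.

Let $\mu\in\mathrm{GW}(k)$ be the index of the $1$-form $dt$ along its zeros on $X_0$, that is, its localized Euler number (§2). This is the quadratic version of Bloch's localized Chern number. If the zeros are isolated, it is the sum of the $\mathbb A^1$-Milnor numbers.

A *log resolution* is a projective birational morphism $h:Y\to X$ with $Y$ smooth, which is an isomorphism outside $X_0$, such that $Y_0=h^*X_0=\sum N_iE_i$ has snc support. We set $\langle N\rangle=0$ when the integer $N$ is zero in $k$.

Near $Y_0$, the form $dt/t$ has logarithmic poles with residues $N_i$ along
$$D_0=\bigcup_{N_i\ne0\text{ in }k}E_i,$$
and it is regular elsewhere. Its zeros on $Y_0\smallsetminus D_0$ form a proper scheme $Z_0$. Let $\nu\in\mathrm{GW}(k)$ be its index along $Z_0$. Thus $\nu=0$ if all $N_i$ are invertible in $k$. Define the **quadratic Swan conductor** by
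$$\mathrm{Sw}=\sum_{I\ne\emptyset}\ \prod_{i\in I}\bigl(1-\langle N_i\rangle\bigr)\,\chi(E_I^\circ)\;-\;\epsilon^n\nu .$$

**Theorem A (conductor formula).** *For every log resolution,*
$$\chi(X_K)-\chi(X_0)+\mathrm{Sw}=(-1)^{n-1}\langle t\rangle^n\mu\qquad\text{in }\mathrm{GW}(K).$$

This determines $\chi(X_K)$ itself, not only its specialization. It shows that $\mathrm{Sw}$ is independent of the resolution. Comparison with the classical formula [KS] shows that the rank of $\mathrm{Sw}$ is the usual Swan conductor.

In characteristic zero, Hironaka's theorem provides both log resolutions and smooth compactifications. So Theorem A applies to every regular, equidimensional, flat projective scheme over $\mathcal O_{C,c}$. In odd characteristic the existence of a log resolution is a hypothesis. We do not treat characteristic $2$ or mixed characteristic.

**Corollary.**

1. *If $X_0$ is a reduced snc divisor, then $\mathrm{Sw}=0$, so the uncorrected formula holds.*
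2. *In characteristic zero, $\mathrm{Sw}$ depends only on the generic fibre of $f$ and on $c$, and $4\,\mathrm{Sw}=0$. It vanishes if all $N_i$ are squares in $k$, and it can have order exactly $4$ over $\mathbb Q$.*

For the local statement, let $\operatorname{char}k=0$. Let $f$ be a function on a smooth $n$-dimensional variety, with an isolated rational critical point $x$ and $f(x)=0$. Let $\Psi_{f,x}\in\mathrm{SH}(k)$ be the stalk at $x$ of Ayoub's nearby cycles [Ay]. Choose a log resolution $h$ of $\{f=0\}$ near $x$ that is the blow-up of an ideal supported at $x$ and has smooth strict transform. Write $\operatorname{div}(f\circ h)=\sum N_iE_i$.

**Theorem B (Milnor formula).** *With $I$ running over the nonempty sets of exceptional components,*
$$(-1)^{n-1}\deg_x^{\mathbb A^1}(\operatorname{grad}f)=\chi(\Psi_{f,x})-1+\sum_I\prod_{i\in I}\bigl(1-\langle N_i\rangle\bigr)\chi(E_I^\circ).$$

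At a non-rational point, apply this over $k(x)$ and take the trace, using the main theorem of [B+]. By [AIS, Theorem 8.6], the class of $\Psi_{f,x}$ is that of the Denef–Loeser motivic Milnor fibre, which is computed from $h$. So Theorem B computes every $\mathbb A^1$-Milnor number in characteristic zero from a resolution.

For plane curves the resolution can be eliminated. Let $(C_a)_{a\in B}$ be the geometric branches at $x$, and let $\delta$ be the delta invariant. Consider the $k$-vector space of Galois-equivariant maps $z:B\to\bar k$, modulo constants. On it define
$$\Lambda(z)=\sum_{\{a,b\}\subset B,\ a\neq b}(C_a\cdot C_b)\,(z_a-z_b)^2 .$$

**Theorem C (plane curves).** *If $\operatorname{char}k=0$ and $n=2$, then $\Lambda$ is nondegenerate and*
$$\mu_x(f)=\delta\,\mathbb H-\Lambda .$$

This refines the Milnor–Jung formula $\mu=2\delta-|B|+1$. Previously, [Az1] gave a refinement for the singularities treated there, and [CHLW] classified the $\mathbb A^1$-Milnor numbers of plane curves of rank at most $8$.

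The main tool is the following refinement of the classical count of critical points of master functions (see [Si]). Unlike the classical count, it depends on the residues.

**Theorem D (logarithmic Poincaré–Hopf).** *Let $Y$ be smooth and projective of pure dimension $n$, with an snc divisor $D=\bigcup D_i$. Let $\alpha\in H^0(Y,\Omega_Y(\log D))$ have residue $a_i\in k^\times$ along $D_i$. Let $Z$ be its zero locus in $Y\smallsetminus D$, and put $a_I=\prod_{i\in I}a_i$. Then*
$$\operatorname{ind}_Z(\alpha)=\epsilon^n\sum_I(-1)^{|I|}\langle a_I\rangle\,\chi(D_I).$$

The idea of the proofs is that, in Witt cohomology, the localized Euler class of a bundle of odd rank is the boundary of an Euler class of even rank. For a $1$-form, this second class is carried by a polar curve, as in the work of Lê and Teissier. Each term in the formulas above then becomes a sum of residues on that curve.

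## 2. Euler classes in Witt cohomology

An element of $\mathrm{GW}$ is determined by its rank and its class in the Witt ring $W$. We write $\equiv$ for equality in $W$; thus $\epsilon\equiv1$. Recall that $W(K)=W(k)\oplus\langle t\rangle W(k)$. Extensions of odd degree are injective on Witt rings, so we may and do assume that $k$ is infinite.

We use three standard facts. Below, $Y$ is smooth of pure dimension $n$, and $\omega_Y=\det\Omega_Y$.

**(F1) Cycles** [Fa, Mo]. The groups $H^i_Z(Y,\mathbf W(L))$ depend on the line bundle $L$ only modulo squares. They have pullbacks, localization sequences, homotopy invariance and Thom isomorphisms. For $L=\omega_Y$ they are computed by the Gersten complex, which ends in
$$\bigoplus_{\text{curves }\Gamma}W\bigl(k(\Gamma),\Omega_{k(\Gamma)/k}\bigr)\xrightarrow{\ \partial\ }\bigoplus_{\text{closed points }z}W(k(z)).$$
At a smooth point $z$ of $\Gamma$, with uniformizer $\pi$ and a unit $v$,
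$$\partial_z\langle v\pi^r\,d\pi\rangle=\begin{cases}\langle v(z)\rangle&r\text{ odd},\\0&r\text{ even}.\end{cases}$$
The complex is covariant for proper maps. On separable residue field extensions the pushforward is the trace. In particular, for $Z$ proper there is a degree map $\deg:H^n_Z(Y,\mathbf W(\omega_Y))\to W(k)$.

**(F2) Euler classes** [Fa, Le1, BW]. Let $V$ be a bundle of rank $r$, and let $\sigma$ be a section whose zeros lie in $Z$. Pulling back the Thom class by $\sigma$ gives
$$e_Z(V,\sigma)\in H^r_Z(Y,\mathbf W(\det V)).$$
This class is natural and multiplicative. Forgetting supports gives a class $e(V)$ independent of $\sigma$. For a unit $w$ one has $e_Z(V,w\sigma)=\langle w\rangle^re_Z(V,\sigma)$. If $\sigma$ is transversal to the zero section, the class is represented by the zero scheme, oriented by $d\sigma$.

Let $\alpha$ be a $1$-form, and let $Z$ be a proper, open and closed part of its zero locus. The *index* $\operatorname{ind}_Z(\alpha)\in\mathrm{GW}(k)$ has Witt class $\deg e_Z(\Omega_Y,\alpha)$, and its rank is the degree of the localized top Chern class. At an isolated zero it is the local $\mathbb A^1$-degree of the coefficient vector of $\alpha$ in étale coordinates. At a simple zero $z$ it is $\operatorname{Tr}_{k(z)/k}\langle J_z\rangle$, where $J_z$ is the Jacobian determinant of that vector.

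**(F3) Gauss–Bonnet** [Le1, LR, BW]. Let $Y$ be smooth and projective over a field of characteristic $\ne2$. Then $\chi(Y)$ has rank $(-1)^n\deg c_n(\Omega_Y)$. If $n$ is even, $\chi(Y)\equiv\deg e(\Omega_Y)$. If $n$ is odd, $\chi(Y)\equiv0$. An imperfect ground field may be replaced by its perfect closure, which does not change $\mathrm{GW}$.

**Lemma 1.** *Let $V$ have odd rank $r$, and let $\sigma$ be a section with no zeros on $U=Y\smallsetminus Z$. Put $Q=V|_U/\mathcal O\sigma$, and identify $\det Q$ with $\det V|_U$ by $\sigma\wedge-$. Then $\partial\,e(Q)=e_Z(V,\sigma)$.*

*Proof.* Both sides are pulled back along $\sigma$ from the corresponding classes for the tautological section on the total space of $V$. Those classes lie in $H^r_Y(V,\mathbf W(\det V))\cong H^0(Y,\mathbf W)$, so their equality is local on $Y$. By naturality we are reduced to the section $\sigma=\sum x_ie_i$ of the trivial bundle on $\mathbb A^r_k$.

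The image of $e_1$ in $Q$ vanishes exactly on the punctured $x_1$-axis. Near that axis, its coordinates in the basis $e_2,\dots,e_r$ are $-x_2/x_1,\dots,-x_r/x_1$. Also
$$\sigma\wedge e_2\wedge\dots\wedge e_r=x_1\,e_1\wedge\dots\wedge e_r.$$
So $e(Q)$ is the punctured axis with coefficient $\langle x_1(-x_1)^{r-1}dx_1\rangle=\langle x_1\,dx_1\rangle$. Its boundary is the origin with coefficient $\langle1\rangle$, which is the Thom class. ∎

The next lemma is due to Levine [Le2]. We include a short proof.

**Lemma 2.** *If $V$ has rank $2m$ and $M$ is a line bundle, then $e(V\otimes M)=e(V)$ under the identification $\det(V\otimes M)=\det V\otimes(M^m)^2$.*

*Proof.* By Lemma 1, $e(M)=0$. The Gysin sequence then shows that pullback to the complement of the zero section in $M$ is injective. There $M$ has a tautological trivialization, which identifies the two classes. ∎

Consequently, let $Y$ be smooth and projective of even dimension over a field $F\supset k$, and let $\theta$ be a section of $\Omega_Y\otimes M$ with simple zeros. Then
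$$\chi(Y)\equiv\sum_{\theta(z)=0}\operatorname{Tr}_{F(z)/F}\langle J_z\rangle,\tag{2}$$
where $J_z$ is computed in any étale coordinates and any local trivialization of $M$.

## 3. Polar curves

In this section **$n$ is odd**. For a nowhere vanishing $1$-form $\alpha$ on an open set $U\subset Y$, put
$$\tau(\alpha)=e(\Omega_U/\mathcal O\alpha)\in H^{n-1}(U,\mathbf W(\omega_U)),$$
with the determinant identified by $\alpha\wedge-$.

Let $\theta$ be a section of $\Omega_U\otimes M$ whose image in $(\Omega_U/\mathcal O\alpha)\otimes M$ vanishes transversally along a curve $\Gamma$. By Lemma 2, $\tau(\alpha)$ is represented by $\Gamma$ with a coefficient $\langle\eta\rangle$, which we now describe.

Trivialize $M$ locally. Choose a frame $\phi_1=\alpha,\phi_2,\dots,\phi_n$ of $\Omega_U$, and write $\theta=\sum g_l\phi_l$. Then $\Gamma=\{g_2=\dots=g_n=0\}$. By (F2), $\eta$ is the $1$-form on $\Gamma$ defined by
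$$\eta\wedge dg_2\wedge\dots\wedge dg_n=\phi_1\wedge\dots\wedge\phi_n.\tag{3}$$
Since $n-1$ is even, the position of $\eta$ in this product does not matter.

Put $u=g_1|_\Gamma$, so that $\theta=u\alpha$ along $\Gamma$. In étale coordinates $\xi$, write $\theta=\sum\theta_i\,d\xi_i$ and $\alpha=\sum\alpha_i\,d\xi_i$, and set
$$\mathcal J=\det(\partial_j\theta_i-u\,\partial_j\alpha_i)|_\Gamma .$$
Along $\Gamma$, this matrix is the product of $(\partial_jg_l)$ and the coefficient matrix of the $\phi_l$. If $w$ is the determinant of the latter, (3) gives $\mathcal J\eta=w^2\,du$. Hence
$$\langle\eta\rangle=\langle\mathcal J\,du\rangle\quad\text{on each component of }\Gamma\text{ where }\mathcal J\ne0.\tag{4}$$

**Proposition 3 (logarithmic poles).** *Let $Y$ be smooth and projective of odd dimension, with an snc divisor $D$. Let $\alpha$ be a section of $\Omega_Y(\log D)$ on a neighbourhood of $D$, with residues $a_i\in k^\times$. Then $\tau(\alpha)$ is defined on a punctured neighbourhood of $D$, and its boundary along $D$ satisfies*
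$$\deg\partial\tau(\alpha)\equiv\sum_{|I|\text{ odd}}\langle a_I\rangle\chi(D_I).$$

*Proof.* The residues are nonzero, so $\alpha$ has no zeros as a section of $\Omega_Y(\log D)$ on some neighbourhood $Y'$ of $D$. Put $Q=\Omega_{Y'}(\log D)/\mathcal O\alpha$.

*Choice of $\theta$.* Take $M$ so ample that the global sections of $\Omega_Y\otimes M$ generate $1$-jets. Let $S\subset Y$ be smooth and locally closed, and let $V$ be a locally free quotient of $\Omega_Y|_S$. Having a non-transversal zero at a given point is a condition of codimension greater than $\dim S$. So a general global section $\theta$ has transversal image in $V\otimes M$, in any characteristic. We can therefore choose $\theta$ with two properties.

- For each $I$, including $\emptyset$, the pullback $\theta_I\in H^0(D_I,\Omega_{D_I}\otimes M)$ has only simple zeros, all in $D_I^\circ$.
- The image of $\theta$ in $Q\otimes M$ is transversal on $Y'\smallsetminus D$.

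Let $\Gamma\subset Y'$ be the zero scheme of the image of $\theta$ in $Q\otimes M$.

*Local equations.* Fix a closed point $z\in D_I^\circ$, with $I=\{1,\dots,r\}$ and $r\ge1$. Trivialize $M$ near $z$. Choose étale coordinates $x_1,\dots,x_r,y_1,\dots,y_{n-r}$ with $D_i=\{x_i=0\}$, and write
$$\theta=\sum b_i\,dx_i+\sum c_j\,dy_j,\qquad \alpha=\sum A_i\frac{dx_i}{x_i}+\sum B_j\,dy_j,\qquad A_i(z)=a_i.$$
With $u$ as an extra variable, $\Gamma$ is given near $z$ by
$$x_ib_i-uA_i=0,\qquad c_j-uB_j=0.\tag{5}$$
At $z$, the first equations force $u=0$. So $z\in\Gamma$ if and only if $z$ is a zero of $\theta_I$.

Assume that $z\in\Gamma$. Then $b_i(z)\ne0$, since otherwise $z$ would be a zero of $\theta_{I\smallsetminus\{i\}}$ outside $D^\circ_{I\smallsetminus\{i\}}$.

Let $v$ be the Jacobian determinant of (5) with respect to $(x,y)$. At $z$ the matrix is block triangular, and
$$v(z)=b_1(z)\cdots b_r(z)\,J_z\ne0,$$
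where $J_z$ is the Jacobian determinant of $\theta_I$ (equal to $1$ if $r=n$). So $\Gamma$ is a smooth curve at $z$ with uniformizer $u$, and
$$x_i=\frac{a_i}{b_i(z)}\,u+O(u^2).$$

*The residue.* The left sides of (5) are the coefficients of $\theta-u\alpha$, with the first $r$ multiplied by $x_1,\dots,x_r$. These coefficients vanish on $\Gamma\smallsetminus D$, so $v=x_1\cdots x_r\,\mathcal J$ there. Hence
$$\mathcal J=\bigl(b_1(z)\cdots b_r(z)\bigr)^2\,a_I^{-1}J_z\,u^{-r}\,(1+O(u)).$$
By (4), the boundary of $\tau(\alpha)$ at $z$ is $\langle a_IJ_z\rangle$ if $r$ is odd, and $0$ if $r$ is even. When $r$ is odd, $D_I$ has even dimension. Summing traces over the zeros of $\theta_I$ and applying (2) gives $\langle a_I\rangle\chi(D_I)$. ∎

**Proposition 4 (the generic fibre).** *Let $f:X\to C$ be as in Theorem A, with $n$ odd. Write $\chi(X_K)\equiv q_0+\langle t\rangle q_1$ with $q_0,q_1\in W(k)$. Then the boundaries along $X_0$ satisfy*
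$$\deg\partial\tau(dt/t)=q_0,\qquad \deg\partial\tau(dt)=q_1.$$

*Proof.* Let $\alpha=g\,dt$, with $g=1/t$ or $g=1$. Over a punctured neighbourhood of $c$, the map $f$ is smooth and $\Omega_X/\mathcal O\alpha=\Omega_{X/C}$.

Choose a section $\theta$ of $\Omega_X\otimes M$ whose pullback to the generic fibre has simple zeros. This is possible by the dimension count above, because the $k$-points are Zariski dense in an affine space over $k(C)$. After shrinking the punctured neighbourhood, the curve $\Gamma$ is finite étale over it.

Take étale coordinates $t,y_2,\dots,y_n$ and the frame $g\,dt,dy_2,\dots,dy_n$. Then (3) gives $\eta=g\,dt/J$, where $J$ is the Jacobian determinant of $\theta$ along the fibres. By (2) over $k(C)$, the pushforward of this cycle to $C$ is $\chi(X_{k(C)})\cdot\langle g\,dt\rangle$. Proper pushforward commutes with $\partial$, so
$$\deg\partial\tau(g\,dt)=\partial_c\bigl((q_0+\langle t\rangle q_1)\langle g\,dt\rangle\bigr).$$
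This equals $q_0$ for $g=1/t$, and $q_1$ for $g=1$. ∎

## 4. Proof of Theorem D

As a section of $\Omega_Y(\log D)$, the form $\alpha$ has no zeros on $D$. So $Z$ is proper, and $\operatorname{ind}_Z(\alpha)$ has rank $\deg c_n(\Omega_Y(\log D))$. The residue sequences give the classical identity
$$\deg c_n(\Omega_Y(\log D))=(-1)^n\sum_I(-1)^{|I|}\operatorname{rk}\chi(D_I).$$
It remains to compare Witt classes.

*Suppose $n$ is odd.* The class $\tau(\alpha)$ is defined on $Y\smallsetminus(Z\sqcup D)$. Its boundary has total degree zero, because $Y$ is proper. By Lemma 1 and Proposition 3,
$$\operatorname{ind}_Z(\alpha)+\sum_{|I|\text{ odd}}\langle a_I\rangle\chi(D_I)\equiv0 .$$
If $|I|$ is even, then $D_I$ has odd dimension and $\chi(D_I)\equiv0$. This proves the formula.

*Suppose $n$ is even.* On $\mathbb P^1$ take $\beta=dy/y+dy/(y-1)$. It has residues $1,1,-2$ and a single zero, at $y=1/2$, of index $\langle-8\rangle$.

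Both sides of the formula are multiplicative when we pass from $\alpha$ and $\beta$ to the form $\alpha+\beta$ on $Y\times\mathbb P^1$. By the odd case, the formula holds for $\beta$ and for $\alpha+\beta$. Cancelling the unit $\langle-8\rangle$ proves it for $\alpha$. ∎

## 5. Proof of Theorem A

Put $N_I=\prod_{i\in I}N_i$ and
$$T=\sum_{I\ne\emptyset}(-1)^{|I|}\langle N_I\rangle\chi(E_I).$$
By our convention, only strata of $D_0$ contribute to $T$.

Expand the products in the definition of $\mathrm{Sw}$, and use $\chi(E_J)=\sum_{I\supset J}\chi(E_I^\circ)$. This gives $\mathrm{Sw}=\chi(Y_0)+T-\epsilon^n\nu$. Also $\chi(Y_0)-\chi(X_0)=\chi(Y)-\chi(X)$. So Theorem A is equivalent to
$$\chi(X_K)+\chi(Y)-\chi(X)+T-\epsilon^n\nu=(-1)^{n-1}\langle t\rangle^n\mu.\tag{6}$$

**Witt classes for odd $n$.** Write $\chi(X_K)\equiv q_0+\langle t\rangle q_1$. Proposition 4 and Lemma 1, applied on $X$, give $q_1\equiv\mu$.

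Next apply Proposition 4 on $Y$, which has the same generic fibre. Near $Y_0$, the class $\tau(dt/t)$ is already defined on the complement of $Z_0\sqcup D_0$. Its boundary along $Z_0$ has degree $\nu$, by Lemma 1. Its boundary along $D_0$ has degree $-T$, by Proposition 3 and the vanishing in $W(k)$ of the terms of $T$ with $|I|$ even. So $q_0\equiv\nu-T$.

Since $\chi(X)\equiv\chi(Y)\equiv0$, equation (6) holds in $W(K)$.

**An auxiliary function.** For the remaining cases we use a global argument. By Bertini's theorem, there is a finite map $s:C\to\mathbb P^1$ with simple zeros and poles, such that $s(c)=0$ and $f$ is smooth over all the other zeros and over all the poles. Let $m=\deg s$.

Let $F_0$ be the union of the fibres of $f$ over the zeros other than $c$. Let $F_\infty$ be the union of the fibres over the poles. Geometrically, these consist of $m-1$ and $m$ smooth fibres respectively.

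Let $Z'$ be the zero locus of $ds$ on $X\smallsetminus(X_0\cup F_0\cup F_\infty)$. It is closed in a finite union of fibres, so it is proper. Put $\rho=\operatorname{ind}_{Z'}(ds)$. We compare two sections.

- On $X$, the form $ds$ is a section of $\Omega_X(2F_\infty)$. Its zeros are $Z'$ and the zeros of $dt$ on $X_0$.
- On $Y$, the form $ds/s$ is logarithmic along $D_0\sqcup F_0\sqcup F_\infty$, with residues $N_i$, $1$ and $-1$ respectively. Its zeros are $Z'\sqcup Z_0$.

Near the special fibre, these forms are unit multiples of $dt$ and $dt/t$. Near $Z'$, they are unit multiples of each other. Multiplication by a unit does not change the rank of an index. For even $n$ it does not change the Witt class either, by (F2).

**Witt classes for even $n$.** Now $X_K$, $F_0$ and $F_\infty$ have odd dimension, so their Euler characteristics vanish in the Witt ring. Lemma 2 and (F3) on $X$, and Theorem D on $Y$, give
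$$\mu+\rho\equiv\chi(X),\qquad \nu+\rho\equiv\chi(Y)+T.$$
The first identity is a form of Levine's Riemann–Hurwitz formula. Subtracting gives (6) in $W(K)$.

**Ranks for all $n$.** In this paragraph each symbol denotes its rank. All smooth geometric fibres have Euler characteristic $\chi(X_K)$. Since $F_\infty$ has trivial normal bundle,
$$\mu+\rho=\deg c_n(\Omega_X(2F_\infty))=(-1)^n\bigl(\chi(X)-2m\,\chi(X_K)\bigr).$$
Theorem D gives
$$\nu+\rho=(-1)^n\bigl(\chi(Y)+T-(2m-1)\chi(X_K)\bigr).$$
Subtracting gives the equality of ranks in (6). This proves Theorem A. ∎

**A wild example.** Let $\operatorname{char}k=p$ and $n=1$, and suppose that $t=x^p+x^{p+2}$ near a rational point. Then $dt/t=2x\,dx/(1+x^2)$ has index $\langle2\rangle$ there. The point contributes $1+\langle-2\rangle$ to $\mathrm{Sw}$, refining the classical Swan conductor $2$.

## 6. Proofs of Theorem B and the Corollary

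Let $\operatorname{char}k=0$. Following Deligne [De], we first make the singularity global.

**Lemma 5.** *Every isolated rational critical point $(f,x)$ with $f(x)=0$ is isomorphic, on henselian local rings, to the unique critical point on $X_0$ of some flat morphism $t:X\to\mathbb P^1$ with $X$ smooth and projective.*

*Proof.* Identify the henselian local ring at $x$ with that of $\mathbb A^n$ at $0$. Let $\mathfrak m$ be its maximal ideal and $\mathfrak j$ the Jacobian ideal of $f$. Tougeron's implicit function theorem [To], which is a consequence of Hensel's lemma, shows that every function congruent to $f$ modulo $\mathfrak m\mathfrak j^2$ is obtained from $f$ by a $k$-automorphism. Choose $r$ with $\mathfrak m^r\subset\mathfrak m\mathfrak j^2$.

Take general forms $F,G$ on $\mathbb P^n$ of the same degree $d>r$, subject to $F-f\in\mathfrak m^r$ and $G-1\in\mathfrak m^r$ in the affine chart. The linear system for $F$ has the origin as its only base point, and the one for $G$ has no base point. By Bertini's theorem, $\{F=0\}$ is smooth away from the origin and meets $\{G=0\}$ transversally.

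Let $X$ be the blow-up of $\mathbb P^n$ along $F=G=0$, and let $t=F/G$. Then $X_0\cong\{F=0\}$ and $t-f\in\mathfrak m^r$. ∎

*Proof of Theorem B.* The index of $df$ and the stalk $\Psi_{f,x}$ depend only on the henselian germ. The $\mathfrak m$-primary ideal defining $h$ also transfers along an isomorphism of henselian germs. So we may work on the variety $X$ of Lemma 5, where $h$ gives a log resolution of $X_0$.

The strict transform has multiplicity one, so strata contained in it contribute nothing to $\mathrm{Sw}$. Hence $\mathrm{Sw}$ is the sum in Theorem B.

For a proper family, $\operatorname{sp}_t\chi(X_K)$ is the compactly supported Euler characteristic of the nearby cycles $\Psi_f\mathbf 1$ on $X_0$ ([LPS, Proposition 8.1]; see also [Az2, §3]). Over the smooth locus of $f$ one has $\Psi_f\mathbf 1=\mathbf 1$. By additivity,
$$\operatorname{sp}_t\chi(X_K)-\chi(X_0)=\chi(\Psi_{f,x})-1.$$
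Applying $\operatorname{sp}_t$ to Theorem A finishes the proof. ∎

*Proof of the Corollary.* For (1), take $Y=X$. Then all $N_i$ equal $1$ and $\nu=0$.

For (2), two models with the same generic fibre are dominated near $c$ by a common log resolution. Since $\mathrm{Sw}$ can be computed from any log resolution, it is the same for both. Each positive integer $N$ is a sum of four squares, so it is a similarity factor of the Pfister form $4\langle1\rangle$. Thus $4(1-\langle N\rangle)=0$, and $4\,\mathrm{Sw}=0$. The assertion about squares is immediate.

Finally, globalize $y^2-x^6$ over $\mathbb Q$ by Lemma 5. The exceptional curves form a chain with multiplicities $2,4,6$, and the last one meets both branches. Hence
$$\mathrm{Sw}\equiv-(1-\langle2\rangle)-3(1-\langle6\rangle)\equiv\langle2\rangle-\langle6\rangle .$$
This has order $4$, because $3$ is not a sum of two rational squares. ∎

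**The correction terms in (1).** Consider the cone over a smooth hypersurface $V\subset\mathbb P^{n-1}$ of degree $e$ prime to the characteristic. One blow-up is a log resolution, and
$$\mathrm{Sw}=(1-\langle e\rangle)\,\chi(\mathbb P^{n-1}\smallsetminus V).$$
For odd $n$ this equals $1-\langle e\rangle$, which gives (1). For even $n$, the left side of (1) has Witt class $\chi(V)-1$, and Theorem A becomes $\langle e\rangle\chi(V)-1\equiv-\mu$. This again gives (1). So both corrections in (1) come from the quadratic Swan conductor.

## 7. Proof of Theorem C

Globalize by Lemma 5. Resolve by blowing up closed points, starting with $x$, until the total transform is snc and the strict transform is smooth.

Blowing up a point $q$ adds $\langle-1\rangle\operatorname{Tr}_{k(q)/k}\langle1\rangle$ to $\chi$. Smooth projective curves have $\chi\equiv0$. So (6) gives $\mu_x(f)\equiv P-R$, where
$$P=\sum_{\text{centres }q}\operatorname{Tr}_{k(q)/k}\langle1\rangle,\qquad R=\sum_{i<j}\ \sum_{w\in E_i\cap E_j}\operatorname{Tr}_{k(w)/k}\langle N_iN_j\rangle .$$
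We show that $R\cong P\perp\Lambda$ by decomposing one quadratic form in two ways.

Work over $\bar k$, locally at $x$. Now let the $E_i$ be the geometric exceptional curves and the strict transforms $\tilde C_a$ of the branches. Their dual graph is a tree with a Galois action. On the space $V$ of $\bar k$-valued functions on its vertices, modulo constants, consider
$$\Phi(z)=\sum_{\text{edges }ij}N_iN_j(z_i-z_j)^2 .$$
The Galois group acts semilinearly, so $\Phi$ descends to a form over $k$.

*First decomposition.* Orient the edges away from the first exceptional curve, which is Galois fixed. Taking differences along edges identifies $V$ equivariantly with the space of functions on edges. So the descended form is $R$. In particular it is nondegenerate.

*Second decomposition.* To a function $z$ attach the divisor $D_z=\sum z_iN_iE_i$, with coefficients in $\bar k$. Let $V'$ consist of the functions vanishing at the branch vertices. Let $V''$ consist of those with $D_z=\sum_a z_a\,h^*C_a$, modulo constants. Then $V=V'\oplus V''$, equivariantly.

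An exceptional curve $E_i$ satisfies $E_i\cdot\sum_jN_jE_j=0$. Therefore
$$D_z\cdot E_i=\sum_{j\text{ adjacent to }i}N_j(z_j-z_i).\tag{7}$$
The bilinear form of $\Phi$ is
$$\Phi(z',z)=\sum_iz_i'N_i\sum_{j\text{ adjacent to }i}N_j(z_i-z_j).\tag{8}$$
So $\Phi(z',z)=-D_{z'}\cdot D_z$ whenever $z'\in V'$. This has two consequences.

First, $V'\perp V''$, because pullbacks of divisors are orthogonal to exceptional curves.

Second, $\Phi|_{V'}$ is the negative of the intersection form on exceptional divisors. The total transforms of the exceptional curves are an orthonormal basis for it, and Galois permutes them as it permutes the geometric centres. Hence $\Phi|_{V'}$ descends to $P$.

Now let $z\in V''$. Let $E_{v(a)}$ be the exceptional curve meeting $\tilde C_a$, and let $m_{ab}$ be its multiplicity in $h^*C_b$. Then
$$N_{v(a)}=\sum_bm_{ab},\qquad N_{v(a)}z_{v(a)}=\sum_bm_{ab}z_b.$$
For $b\ne a$, the projection formula gives $m_{ab}=\tilde C_a\cdot h^*C_b=C_a\cdot C_b$. By (7), only the branch vertices contribute to (8). Therefore
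$$\Phi(z)=\sum_az_aN_{v(a)}(z_a-z_{v(a)})=\sum_a\sum_{b\ne a}(C_a\cdot C_b)\,z_a(z_a-z_b)=\Lambda(z).$$

Thus $R\cong P\perp\Lambda$. It follows that $\Lambda$ is nondegenerate and $\mu_x(f)\equiv-\Lambda$. The ranks of $\mu_x(f)$ and $\delta\mathbb H-\Lambda$ agree by the classical formula $\mu=2\delta-|B|+1$ [Mi]. ∎

**Examples.** A geometrically unibranch singularity has $\mu_x(f)=\delta\mathbb H$.

For the $D_6$ singularity $y(x^2-by^4)$, the intersection numbers are $1,1,2$ and $\delta=4$. One finds $\Lambda=\langle2\rangle+\langle10b\rangle$, so $\mu_x(f)=2\mathbb H+\langle-2\rangle+\langle-10b\rangle$. This accounts for the summand $\langle-2\rangle$ in the rank $6$ case of the classification in [CHLW].
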